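\documentclass[reqno]{amsart}
\usepackage{amssymb,enumitem}
\setlist[enumerate,1]{label=(\alph*)}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fo}{\mathfrak o}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}

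\title[The Kac--Weisfeiler property]{The Kac--Weisfeiler property for quantizations of symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a conical symplectic singularity and $A$ any filtered quantization of its reduction modulo a large prime $p$. We prove that the spectrum of the center of $A$ is the Frobenius twist of a Poisson deformation of $X$, and that a simple $A$-module supported on a symplectic leaf of dimension $2m$ has dimension divisible by $p^m$. For the nilpotent cone, this is the Kac--Weisfeiler conjecture, proved by Premet. No symplectic resolution is required. The proof combines a degeneration to a Weyl algebra with the rigidity of an Azumaya algebra on an auxiliary singularity, built from a Cox ring. It applies in particular to spherical symplectic reflection algebras and to conical Coulomb branches.
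\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $\mathfrak g$ be the Lie algebra of a reductive group over an algebraically closed field $k$ of characteristic $p>0$. Each simple $\mathfrak g$-module $V$ has a $p$-character $\chi\in\mathfrak g^*$, with coadjoint orbit $\mathbb O_\chi$. Weisfeiler and Kac \cite{WK71} conjectured that
\begin{equation}\label{eq:KW}
p^{\frac12\dim\mathbb O_\chi}\quad\text{divides}\quad\dim V .
\end{equation}
Under mild assumptions on $p$, this was proved by Premet \cite{Pre95}. Other proofs were given by Premet and Skryabin \cite{PS99} and, for $p$ large, by Bezrukavnikov, Mirkovi\'c and Rumynin \cite{BMR08}.

\subsection{}
The central reductions of $U(\mathfrak g)$ quantize the nilpotent cone, which is the basic example of a conical symplectic singularity. Quantizations of other examples have been studied extensively in positive characteristic, notably for symplectic resolutions \cite{BK08,Kal08}, Cherednik algebras \cite{BFG06} and Coulomb branches \cite{Lon21,Web19}. Tikaradze \cite{Tik10} conjectured an analogue of \eqref{eq:KW} for almost commutative algebras with a large center and finitely many symplectic leaves, and proved a statement of this type for rational Cherednik algebras.

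The proofs of \eqref{eq:KW} use structures which are absent in general. Those in \cite{Pre95,PS99} use a group which acts on the algebra and is transitive on each leaf. The one in \cite{BMR08} uses the Springer resolution, and many symplectic singularities have no symplectic resolution.

\subsection{}
In this paper we prove the analogue of \eqref{eq:KW} for every conical symplectic singularity, in large characteristic. For a variety $N$, set $N_0=N$ and let $N_{i+1}$ be the reduced singular locus of $N_i$. We call the connected components of the sets $N_i\setminus N_{i+1}$ the \emph{smooth strata} of $N$.

\begin{theoremintro}\label{thm:1}
Let $X$ be a complex conical symplectic singularity and $X_k$ its reduction to an algebraically closed field of characteristic $p\gg0$. Let $A$ be any filtered quantization of $X_k$.
\begin{enumerate}
\item The center $Z(A)$ satisfies $\gr Z(A)=k[X]^p$. Its spectrum is the Frobenius twist of a Poisson deformation of $X_k$, whose symplectic leaves are the smooth strata.
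\item If the central character of a simple $A$-module $V$ lies on a stratum of dimension $2m$, then $p^m$ divides $\dim V$.
\end{enumerate}
\end{theoremintro}

The condition $p\gg0$ is made precise in Section~\ref{ss:reduction}. It depends only on $X$, and not on $A$ or $V$. We now describe the three steps of the proof.

\subsection{}
The first step is a degeneration. The Rees construction places a quantization in a family with parameter $t$, which is commutative at $t=0$. Consider an arc of central characters which tends, as $t\to0$, to a point where the Poisson bracket has rank $2m$. After rescaling the generators, any module along the arc degenerates to a module over the $m$th Weyl algebra, so its dimension is divisible by $p^m$ (Proposition~\ref{prop:generic}). For restricted Lie algebras, a generic statement of this kind is due to Premet and Skryabin \cite{PS99}.

\subsection{}
The main difficulty is to return from generic $t$ to $t=1$, since simple modules may break up under specialization. We exclude this for \emph{rigid} singularities, by which we mean those with torsion class group and singular locus of codimension at least $4$.

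\begin{theoremintro}\label{thm:2}
Let $M$ be a rigid conical symplectic singularity and $D$ the Rees algebra of its quantization, reduced modulo $p\gg0$. The center of $D$ is isomorphic to $k[M]^p[t]$. As a family of $k[M]^p$-algebras, $D$ is constant in the formal neighbourhood of $t=1$.
\end{theoremintro}

An equivariant version is given in Theorem~\ref{thm:rigid}. The description of the center uses the restricted structures of Bezrukavnikov and Kaledin \cite{BK08}. The constancy follows from the rigidity of an Azumaya algebra, in analogy with the rigidity of tilting bundles used in \cite{Kal08}.

\subsection{}
The last step takes place over $\C$ and reduces the general case to the rigid one.

\begin{theoremintro}\label{thm:3}
Every conical symplectic singularity is a Hamiltonian reduction of a rigid one by a torus.
\end{theoremintro}

The precise statement is Theorem~\ref{thm:cover}. The rigid singularity is obtained from the Cox ring of Namikawa's universal Poisson deformation, and its bracket is a version in several parameters of Kaledin's twistor construction \cite{Kal08}. The model is the affine closure of $T^*(G/U)$, see \cite{Gan24}, whose reduction by the maximal torus is the nilpotent cone.

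\subsection{}
To our knowledge, Theorem~\ref{thm:1}(b) is new already for spherical symplectic reflection algebras of general finite groups and for Coulomb branches without a symplectic resolution. Our bound on $p$ is not effective. We do not address the conjecture of \cite{Tik10} in small characteristic, or for Poisson varieties which are not reductions of symplectic singularities.

\subsection{Outline}
Section~\ref{s:prelim} collects the required facts on symplectic singularities and their reduction modulo $p$. Theorem~\ref{thm:2} is proved in Section~\ref{s:rigid}. In Section~\ref{s:KW} we deduce Theorem~\ref{thm:1}, using Theorem~\ref{thm:3}, whose proof occupies Section~\ref{s:cover}. Section~\ref{s:app} contains applications.

\section{Symplectic singularities and their quantizations}\label{s:prelim}

In this section we fix terminology, recall the results of Namikawa and Losev, and set up the reduction modulo $p$. The ground field is $\C$ until Section~\ref{ss:reduction}.

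\subsection{Conical symplectic singularities}\label{ss:css}
A normal variety $X$ has \emph{symplectic singularities} if its smooth locus carries a symplectic form $\omega$ which extends to a regular form on a resolution \cite{Bea00}. Given $\omega$, this holds if and only if $X$ has rational Gorenstein singularities \cite{Bea00,Nam01a}. The smooth strata of $X$ are then Poisson and symplectic, so they are its symplectic leaves \cite{Kal06}.

We call $X$ \emph{conical} if it is affine, $\C[X]$ is non-negatively graded with $\C[X]_0=\C$, and $\omega$ has degree $d>0$. The Poisson bracket has degree $-d$. A \emph{filtered quantization} of $X$ is a filtered algebra $A$ with $[A_{\le i},A_{\le j}]\subset A_{\le i+j-d}$, together with an isomorphism of graded Poisson algebras $\gr A\simeq\C[X]$. The same definition applies over any field. Multiplying all degrees by a positive integer does not affect these notions.

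\begin{lemma}\label{lem:positive}
Let $X$ be a conical symplectic singularity.
\begin{enumerate}
\item $\C[X]$ has no nonzero derivation of degree $\le-d$ and no nonzero alternating biderivation of degree $\le-2d$.
\item Every homogeneous Poisson derivation of $\C[X]$ is Hamiltonian.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta\ne0$ be an $i$-form of degree $w$ on $X^{\rm reg}$, with $i\ge1$. By \cite{Keb13}, reflexive forms have a functorial pull-back along all morphisms of klt varieties. Pull $\eta$ back along the action map $\mathbb A^1\times X\to X$. The restriction of the result to $\{z\}\times X^{\rm reg}$ is $z^w\eta$ for $z\neq0$. It vanishes for $z=0$, where the map factors through a point. Hence $w>0$.

Through $\omega$, a derivation of degree $e$ is a $1$-form of degree $e+d$, and an alternating biderivation of degree $e$ is a $2$-form of degree $e+2d$. This proves (a). A Poisson derivation corresponds to a closed form $\eta$, and $\eta=w^{-1}\dd(\iota_{\sf eu}\eta)$ for the Euler field $\sf eu$. This proves (b).
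\end{proof}

\subsection{Deformations and quantizations}
Let $Y\to X$ be a $\Q$-factorial terminalization, $Y^\circ$ the smooth locus of $Y$, and $\fP=H^2(Y^\circ,\C)$. The bracket and the $\C^\times$-action lift to $Y$. A \emph{graded Poisson deformation} is a flat $\C^\times$-equivariant Poisson deformation over a finitely generated positively graded algebra.

\begin{theorem}[\cite{Nam01b,Nam08,Nam11,Nam15}, see also \cite{Los22,LMM21}]\label{thm:Nam}\hfill
\begin{enumerate}
\item A symplectic singularity is terminal if and only if its singular locus has codimension $\ge4$. One has $H^1(Y^\circ,\cO)=0$, and the first Chern class is an isomorphism $\Pic(Y)\otimes\C\to\fP$.
\item There is a graded Poisson deformation $\cY\to\fP$ of $Y$, with $\fP^*$ in degree $d$, whose Kodaira--Spencer map is the identity. Any graded Poisson deformation of $Y$ is isomorphic to the pull-back of $\cY$ along a unique graded map.
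\item The variety $\cX=\Spec\C[\cY]$ is a graded Poisson deformation of $X$ over $\fP$, and $H^1(\cY,\cO)=0$. The map $\cY\to\cX$ is projective, birational on each fibre, and an isomorphism over a dense open subset of $\fP$.
\end{enumerate}
\end{theorem}

We write $X_\mu$ for the fibre of $\cX$ over $\mu\in\fP$. Every point of $\cX$ or $\cY$ has a limit in the central fibre under the $\C^\times$-action. This has two consequences. First, by \cite{Elk78}, $\cX$ has rational Gorenstein singularities and every $X_\mu$ has symplectic singularities. Second, let $\cY^\circ$ be the open set where $\cY\to\fP$ is smooth with symplectic fibres. By semicontinuity, its complement has codimension $\ge4$ in each fibre.

Moreover, $\C^\times$-equivariant line bundles extend from $Y$ to $\cY$. This follows from $H^1(Y,\cO)=H^2(Y,\cO)=0$ and the equivariant Grothendieck existence theorem, as in \cite{Nam08}.

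\begin{theorem}[{\cite[Sec.~3]{Los22}}]\label{thm:Losev}
There are a finite group $\mathsf W\subset GL(\fP)$ and a filtered $\C[\fP]^{\mathsf W}$-algebra whose specializations are all the filtered quantizations of $X$. Any filtered $\C[\fP]$-algebra quantizing $\C[\cX]$ is obtained from it by base change along a filtered homomorphism $\C[\fP]^{\mathsf W}\to\C[\fP]$ whose associated graded is the inclusion.
\end{theorem}

\subsection{Rigid covers}\label{ss:covers}
A conical symplectic singularity $M$ is \emph{rigid} if $\Cl(M)$ is torsion and its singular locus has codimension $\ge4$. Such an $M$ is its own terminalization and has $\fP=0$. Hence all its graded Poisson deformations are trivial.

By a \emph{Hamiltonian action} of $T=(\C^\times)^r$ on $M$, we mean an action commuting with the grading, together with elements $\lambda_1,\dots,\lambda_r\in\C[M]^T$ of degree $d$ such that $\{\lambda_a,f\}=\nu_af$ whenever $f$ has weight $\nu\in\Z^r$. Throughout, \emph{degree} refers to the conical grading and \emph{weight} to $T$.

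\begin{definition}
A \emph{rigid cover} of $X$ is a rigid $M$ with a Hamiltonian torus action and an isomorphism of graded Poisson algebras $\C[M]^T\simeq\C[\cX]$ which takes $\lambda_1,\dots,\lambda_r$ to a basis of $\fP^*$.
\end{definition}

\begin{lemma}\label{lem:moment}
Let $M$ be rigid with a Hamiltonian action of $T$, and let $\cD$ be a filtered quantization of $M$.
\begin{enumerate}
\item The action lifts to $\cD$. Each $\lambda_a$ has a lift $\ell_a\in\cD^T_{\le d}$ such that $[\ell_a,f]=\nu_af$ for $f\in\cD$ of weight $\nu$.
\item If $M$ is a rigid cover of $X$, every filtered quantization of $X$ is isomorphic to
$A_c=\cD^T/(\ell_1-c_1,\dots,\ell_r-c_r)$ for some $c\in\C^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The filtered automorphisms of $\cD$ form a linear algebraic group, which maps to the graded automorphisms of $\C[M]$ with unipotent kernel. The image contains $T$, since the derivations $\{\lambda_a,\cdot\}$ lift to inner ones. Hence $T$ lifts. By Lemma~\ref{lem:positive}(b) and descending induction on the degree, any derivation of $\cD$ preserving the filtration is $\ad\ell$ with $\ell\in\cD_{\le d}$. We apply this to the generators of $\operatorname{Lie}T$ and take components of weight zero to get (a).

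The algebra $\cD^T$ is a filtered $\C[\fP]$-algebra quantizing $\C[\cX]$. The homomorphism given by Theorem~\ref{thm:Losev} is finite and injective, because its associated graded is. It is therefore surjective on spectra, which gives (b).
\end{proof}

\subsection{Reduction modulo $p$}\label{ss:reduction}
Fix $X$, a rigid cover $M$, and $\cD,\ell_a$ as above. These are defined over a finitely generated subring $S\subset\C$, over which all graded pieces are free. A homomorphism from $S$ to an algebraically closed field $k$ of characteristic $p$ gives reductions $X_k$, $M_k$, $\cD_k$, as well as $A_c$ and $X_\mu$ for $c,\mu\in k^r$.

A statement holds \emph{for $p\gg0$} if, after enlarging $S$ by finitely many elements, it holds for every such homomorphism. When $X$ is defined over a number field, this excludes only finitely many primes.

\begin{lemma}\label{lem:spread}
The following hold for $p\gg0$.
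\begin{enumerate}[label=\textup{(R\arabic*)}]
\item $p>\max(d,2)$, and $S\to k$ lifts to the Witt vectors $W(k)$.
\item $k[M]$ and $k[X]$ are normal Cohen--Macaulay domains, with brackets nondegenerate on the smooth loci. The singular locus of $M_k$ has codimension $\ge4$. The algebra $k[M]^T$ is free over $k[\lambda_1,\dots,\lambda_r]$, with fibre $k[X]$ at $0$.
\item $k[M]$ has no nonzero alternating biderivation of degree $\le-2d$.
\item Every graded Poisson deformation of $k[M]$ over $k[\epsilon]/(\epsilon^2)$, with $\deg\epsilon>0$, is trivial.
\item Every filtered quantization of $X_k$ is isomorphic to some $A_c$, $c\in k^r$.
\item For all $\mu\in k^r$, the smooth strata of $X_\mu$ are Poisson and symplectic.
\end{enumerate}
\end{lemma}

\begin{proof}
For (R1), invert the small primes and make $S$ smooth over $\Z$. The properties in (R2) are constructible. For (R6), the stratification of a fibre over a point of characteristic zero of $\Spec S[\lambda_1,\dots,\lambda_r]$ spreads out over an open subset of the closure of that point. We conclude by Noetherian induction on the generic fibre over $S$.

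Fix a homogeneous presentation of $S[M]$. A biderivation of given degree is determined by its values on pairs of generators, subject to finitely many linear equations over $S$. A first order deformation of given degree is determined by corrections to the relations and to the brackets of generators, again subject to finitely many linear equations. The trivial deformations form the image of the linear map given by changes of generators. Only finitely many degrees can contribute to (R3) and (R4). Both statements thus express the exactness of complexes of finite free $S$-modules, and they hold over $\C$.

For (R5), fix homogeneous generators $x_i$ and relations $f_l$ of $S[X]$. A filtered quantization of $X_k$ is presented by the relations $f_l$ and $[x_i,x_j]-\{x_i,x_j\}$, each modified by terms of lower degree. The coefficients of these terms give a point of an affine space over $S$. The points which define quantizations form a closed subset $Q$: for each $N$, the multiples of the relations of degree $\le N$ must span a space of the least possible dimension. The points whose relations are satisfied by lifts of the $x_i$ in some $A_c$ form a constructible subset $Q'$. By Lemma~\ref{lem:moment}(b), $Q\setminus Q'$ has empty generic fibre over $S$. It becomes empty after localizing $S$.
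\end{proof}

\section{The rigid case}\label{s:rigid}

In this section we work over $k$ with $p\gg0$ and prove Theorem~\ref{thm:2}. Note that a rigid singularity is its own rigid cover, with $T$ trivial.

\subsection{The Rees algebra}
Set $R=k[M]$, $P=R^p$ and $2n=\dim M$. Let $U$ be the smooth locus of $M_k$, which we also regard as an open subset of $\Spec P$. By (R2) and the vanishing of local cohomology below the depth, any maximal Cohen--Macaulay module $F$ over $R$ or $P$ satisfies
\begin{equation}\label{eq:depth}
H^0(U,F)=F,\qquad H^1(U,F)=H^2(U,F)=0 .
\end{equation}

Let $D$ be the Rees algebra of $\cD_k$, with parameter $t$ of degree $1$, and let $Z$ be its center. We write $\bar a$ for the image of $a\in D$ in $D/tD=R$. Set
\[
\hbar=t^d,\qquad \delta_a(b)=\{a,b\}=\hbar^{-1}[a,b]\qquad(a,b\in D).
\]
The derivation $\delta_a$ reduces modulo $t$ to the Hamiltonian vector field $H_a=\{\bar a,\cdot\}$.

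\begin{theorem}\label{thm:rigid}\hfill
\begin{enumerate}
\item There is an isomorphism of $k[t]$-algebras $s\colon P[t]\to Z$ which preserves degrees and weights and reduces modulo $t$ to the inclusion $P\subset R$.
\item Set $u=t-1$ and regard $D$ as a $P$-algebra through $s$. There are compatible weight preserving isomorphisms of $P[u]$-algebras
\[
\cD_k[u]/(u^N)\simeq D/u^ND\qquad(N\ge1),
\]
equal to the identity for $N=1$.
\end{enumerate}
\end{theorem}

The proof takes up Sections~\ref{ss:lifts}--\ref{ss:proof-b}. Compatibility with weights will be obtained as follows.

\begin{remark}\label{rmk:weights}
Let $B'\to B$ be a surjection of $\Z^r$-graded algebras whose kernel $I$ satisfies $I^2=0$. Let $\phi\colon C\to B'$ be a homomorphism lifting a graded one $C\to B$. The components of $\phi$ of nonzero weight take values in $I$. Hence the component of weight zero is again a homomorphism and a lift. The same holds for Poisson homomorphisms if $\{I,I\}=0$.
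\end{remark}

\subsection{Central lifts of $p$th powers}\label{ss:lifts}

\begin{prop}\label{prop:center}
For each $a\in D$, homogeneous in degree and weight, there is a homogeneous central element of the form
\[
z_a=a^p-\hbar^{p-1}g_a,\qquad g_a\in D.
\]
Moreover, $Z/tZ=P$.
\end{prop}

\begin{proof}
We show by induction on $N\ge1$ that, for every $a\in D$, there is $g_a\in D$ with
\begin{equation}\label{eq:approx}
(\delta_a^p-\delta_{g_a})(D)\subset t^ND .
\end{equation}
The case $N=1$ is the argument of \cite{BK08}. On $U$ we have $\omega=\dd\alpha$ with $\alpha=d^{-1}\iota_{\sf eu}\omega$. If $H$ is Hamiltonian, then $L_H\alpha=\dd f$ for some $f\in R$. Thus
\[
\iota_{H^p}\omega=L_H^p\alpha-\dd(\alpha(H^p))=\dd\big(H^{p-1}f-\alpha(H^p)\big),
\]
so $H^p$ is Hamiltonian.

Assume \eqref{eq:approx}, choose $g_a$ for each $a$, and set $z_a=a^p-\hbar^{p-1}g_a$. If $a$ is homogeneous, we choose $g_a$ so that $z_a$ is homogeneous. Let $E_a=t^{-N}(\delta_a^p-\delta_{g_a})$. This is a $k[t]$-linear derivation of $D$, and $\ad z_a=\hbar^pt^NE_a$. Its reduction modulo $t$ is a Poisson derivation. So there is a closed $1$-form $\eta_a$ on $U$ with $\eta_a(H_b)=\overline{E_a(b)}$.

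Any derivation $E$ satisfies $E(b^p)=(\ad b)^{p-1}E(b)$ in characteristic $p$. Therefore
\[
[z_a,z_b]=\hbar^{2p-1}t^N\big(\delta_b^{p-1}E_a(b)-E_a(g_b)\big).
\]
Since $N\ge1$, we have $H_{g_b}=H_b^p$. The last factor thus reduces modulo $t$ to
\[
H_b^{p-1}\big(\eta_a(H_b)\big)-\eta_a(H_b^p)=-\big((\mathsf C\eta_a)(H_b)\big)^p,
\]
by the standard formula for the Cartier operator $\mathsf C$. It follows that $\pi(a,b)=(\mathsf C\eta_a)(H_b)\in R$ is skew-symmetric in $a$ and $b$. In its second argument, it depends only on $\bar b$ and is a derivation. Hence $\pi$ is an alternating biderivation of $R$.

If $\pi\ne0$, its degree $e$ satisfies $pe=-(2p-1)d-N$. Since $p>d$, this forces $e\le-2d$, contradicting (R3). So $\mathsf C\eta_a=0$, that is, $\eta_a$ is locally exact. Local primitives differ by $p$th powers, and $H^1(U,\cO^p)=0$ by \eqref{eq:depth}. Thus $\eta_a$ is exact, and $E_a\equiv\delta_{g'}$ modulo $t$ for some $g'\in D$. Replacing $g_a$ with $g_a+t^Ng'$ completes the induction.

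For homogeneous $a$, the derivation $\delta_a^p-\delta_{g_a}$ has a degree independent of $N$. For large $N$, it therefore kills a finite set of generators of $D$, and $z_a$ is central. Finally, $Z/tZ$ embeds in the Poisson center of $R$, which is $P$ by (R2). The elements $z_a$ show that this embedding is onto.
\end{proof}

By the graded Nakayama lemma, the $z_a$ generate $Z$ over $k[t]$, the algebra $D$ is finite over $Z$, and $D^T$ is finite over $Z^T$.

\subsection{The Poisson bracket on the center}\label{ss:bracket}
By (R1), $D$ has a flat graded lift $\widetilde D$ over $W(k)$. For $z,w\in Z$ with lifts $\tilde z,\tilde w$, let $\langle z,w\rangle$ be the reduction of $[\tilde z,\tilde w]/p$. As is well known, this is independent of the lifts and defines a $k[t]$-linear Poisson bracket on $Z$. The following formula is modelled on the case of the Weyl algebra, treated in \cite{BKK05}.

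\begin{lemma}\label{lem:bracket}
One has $\langle z_a,z_b\rangle\equiv-\hbar^p\{a,b\}^p$ modulo $t\hbar^pD$.
\end{lemma}

\begin{proof}
We use the same letters for lifts to $\widetilde D$. Let $J\subset\widetilde D$ be the two-sided ideal generated by $a$ and $b$, and set
\[
I=p^2\widetilde D+p\hbar^pJ+\hbar^{2p-1}\widetilde D .
\]
There is a homogeneous $\Delta\in\Z[x,y]$ of degree $p-1$ such that
\begin{equation}\label{eq:Delta}
\textstyle\sum_{i=0}^{p-1}x^iy^{p-1-i}=(x-y)^{p-1}+p\,\Delta(x,y).
\end{equation}
Let $\Delta_a$ be its value on left and right multiplication by $a$. The image of $\Delta_a$ lies in $J$, and
\[
\ad(a^p)=\hbar^p\delta_a^p+p\,\Delta_a\circ\ad a .
\]
The same holds for $b$. It follows that $\hbar^{p-1}[a^p,g_b]$, $\hbar^{p-1}[g_a,b^p]$ and $\hbar^{2p-2}[g_a,g_b]$ lie in $I$. Since $[a,b^p]\in\hbar^p\widetilde D+p\widetilde D$, so does $p\,\Delta_a[a,b^p]$. Hence $[z_a,z_b]\equiv\hbar^p\delta_a^p(b^p)$ modulo $I$.

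Expand $\delta_a^p(b^p)$ by the Leibniz rule. By \eqref{eq:Delta}, the terms in which all derivatives fall on a single factor add up to an element of $\hbar^{p-1}\widetilde D+pJ$. Every other term has a coefficient divisible by $p$, and contains an undifferentiated factor $b$ unless it is $p!\,\{a,b\}^p$. Thus
\[
[z_a,z_b]\in p!\,\hbar^p\{a,b\}^p+I .
\]
The left side is divisible by $p$, and $\hbar$ is not a zero divisor in $D$. So the contribution of $\hbar^{2p-1}\widetilde D$ lies in $p\hbar^{2p-1}\widetilde D$. By Wilson's theorem, $\langle z_a,z_b\rangle=\hbar^py$, where $\bar y+\{\bar a,\bar b\}^p$ belongs to the ideal $(\bar a,\bar b)$ of $R$.

This computation did not use homogeneity. Adding scalars to $a$ and $b$, with $g_a$ and $g_b$ fixed, changes $z_a$ and $z_b$ by scalars and leaves $y$ unchanged. Hence $\bar y+\{\bar a,\bar b\}^p$ vanishes at every point of $M_k$.
\end{proof}

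We equip $Z$ with the bracket $\{z,w\}_Z=-\hbar^{-p}\langle z,w\rangle$, of degree $-pd$ and weight zero. Modulo $t$, it is the bracket $\{f^p,g^p\}=\{f,g\}^p$ on $P$.

\subsection{Proof of Theorem~\ref{thm:rigid}, part (a)}
We construct compatible Poisson homomorphisms $s_N\colon P\to Z/t^NZ$ preserving degrees and weights, starting from $s_1=\mathrm{id}$.

Given $s_N$, let $P'$ be the preimage of $s_N(P)$ in $Z/t^{N+1}Z$. It is a first order graded Poisson deformation of $P$, with parameter $\epsilon=t^N$. If $p\nmid N$, the elements of degree divisible by $p$ give a splitting of $P'\to P$. If $p\mid N$, we divide all degrees by $p$ and identify $P$ with $R$ through the Frobenius map. A splitting then exists by (R4). By Remark~\ref{rmk:weights}, we may assume that it preserves weights. This defines $s_{N+1}$.

In each degree the $s_N$ stabilize, giving a Poisson homomorphism $s\colon P[t]\to Z$. It is an isomorphism modulo $t$, and both sides are non-negatively graded and $t$-torsion free. So $s$ is an isomorphism. \qed

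\subsection{Generic divisibility}
Let $(D',Z')$ be either $(D,Z)$ or $(D^T,Z^T)$. Let $\fo=k[[\tau]]$, with maximal ideal $\fm$ and fraction field $K$. Consider a $k$-algebra homomorphism $\chi\colon Z'\to\fo$ such that $0\ne\chi(t)\in\fm$. There is a unique closed point $x$ of $\Spec(D'/tD')$ with $\chi(z)\equiv\bar z(x)$ modulo $\fm$ for all $z\in Z'$.

\begin{prop}\label{prop:generic}
Let $2m$ be the rank of the Poisson bracket of $D'/tD'$ at $x$. For any field extension $K'$ of $K$, every finite-dimensional module over $D'\otimes_{Z'}K'$ has dimension divisible by $p^m$.
\end{prop}

\begin{proof}
The algebra $D'\otimes_{Z'}K$ is finite-dimensional, so it is split by a finite extension. Hence we may assume $K'=K$, and we are free to replace $K$ with a finite extension.

Let $a_1,\dots,a_l$ be homogeneous generators of $D'$ over $k[t]$. We may assume that there are $c_i,\varepsilon\in\fo$ with $c_i^p=\chi(z_{a_i})$ and $\varepsilon^2=\chi(\hbar)$. Let $B$ be the image of $D'\otimes_{Z'}\fo$ in $D'\otimes_{Z'}K$, a finite $\fo$-module. The elements $y_i=\varepsilon^{-1}(a_i-c_i)$ satisfy
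\[
[y_i,y_j]=\{a_i,a_j\},\qquad y_i^p=\varepsilon^{p-2}g_{a_i},\qquad [y_i,b]=\varepsilon\{a_i,b\}\quad(b\in D').
\]
All the right sides lie in $B$. By induction on the number of factors $y_i$ in a word, the ring $B'$ generated by $B$ and the $y_i$ is the sum of the modules $y_1^{e_1}\cdots y_l^{e_l}B$ with $0\le e_i<p$. In particular, $B'$ is finite over $\fo$. Any finite-dimensional module $V$ thus contains a $B'$-stable lattice $L$.

On $L/\fm L$, the element $t$ acts by zero and $a_i=c_i+\varepsilon y_i$ acts by the scalar $\bar a_i(x)$. Therefore every $a\in D'$ acts by $\bar a(x)$, and
\[
[y_i,y_j]=\{\bar a_i,\bar a_j\}(x)\qquad\text{on }L/\fm L .
\]
This scalar matrix has rank $2m$. Suitable linear combinations of the $y_i$ then define an action of the $m$th Weyl algebra over $k$, all of whose simple modules have dimension $p^m$. So $p^m$ divides $\dim_kL/\fm L=\dim_KV$.
\end{proof}

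\subsection{Proof of Theorem~\ref{thm:rigid}, part (b)}\label{ss:proof-b}
The graded $P[t]$-module $D$ is maximal Cohen--Macaulay, since $D/tD=R$ is so over $P$. Hence $D$ is locally free of rank $p^{2n}$ over the smooth variety $U\times\mathbb A^1$. Likewise, $\cD_k=D/uD$ is maximal Cohen--Macaulay over $P$.

We first show that $D$ is Azumaya over $U\times(\mathbb A^1\setminus0)$, by a purity argument as in \cite{Tik11}. The locus where this fails is locally the zero set of the determinant of $D\otimes_ZD^{\rm op}\to\operatorname{End}_Z(D)$. Suppose that it has an irreducible component $C$. Then $\dim C\ge2n$, and the closure $\overline C$ in $\Spec P[t]$ is a cone. So $\overline C\cap\{t=0\}$ has dimension at least $2n-1$ and contains a point $x$ of $U$.

Choose an arc $\Spec k[[\tau]]\to\overline C$ with closed point at $x$ and generic point in $C$. The geometric generic fibre of $D$ along this arc has dimension $p^{2n}$. By Proposition~\ref{prop:generic}, its simple modules have dimension at least $p^n$. It is therefore a matrix algebra, a contradiction.

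Let $\mathcal A$ be the Azumaya algebra on $U$ defined by $\cD_k$. Suppose that we have a weight preserving $P$-algebra section $\phi_N\colon\cD_k\to D/u^ND$ of the projection. On an affine open subset of $U$, the relative Hochschild cohomology of $\mathcal A$ vanishes in positive degrees. Hence $\phi_N$ lifts locally to $D/u^{N+1}D$, and the local lifts form a torsor under the sheaf of $\cO$-linear derivations of $\mathcal A$, which is $\mathcal A/\cO$. By \eqref{eq:depth}, the outer terms of the exact sequence
\[
H^1(U,\mathcal A)\to H^1(U,\mathcal A/\cO)\to H^2(U,\cO)
\]
vanish. So a lift exists over $U$. Taking global sections and using \eqref{eq:depth} again, we obtain a lift $\phi_{N+1}$. Its component of weight zero is still a $P$-algebra section, by Remark~\ref{rmk:weights}. The $k[u]$-linear extensions of the $\phi_N$ are the required isomorphisms. \qed

\section{The Kac--Weisfeiler property}\label{s:KW}

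In this section we prove Theorem~\ref{thm:1}. We fix a rigid cover $M$ of $X$, provided by Theorem~\ref{thm:cover}, and keep the notation of Section~\ref{s:rigid}. Note that $P^T=k[\cX]^p$.

\subsection{The main theorem}
In view of (R5) and (R6), Theorem~\ref{thm:1} is a consequence of the following statement. The superscript $(1)$ denotes the Frobenius twist.

\begin{theorem}\label{thm:main}
Let $p\gg0$ and $c\in k^r$.
\begin{enumerate}
\item One has $\gr Z(A_c)=k[X]^p$, and $s$ induces an isomorphism $k[X_\mu]^{(1)}\simeq Z(A_c)$ for some $\mu\in k^r$.
\item Let $V$ be a simple $A_c$-module whose central character corresponds to $x\in X_\mu$. If the Poisson bracket of $X_\mu$ has rank $2m$ at $x$, then $p^m$ divides $\dim V$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}, part (a)}
Regard $\ell_a$ as an element of $D$ of degree $d$. Then $\ell_aw=w(\ell_a+\nu_a\hbar)$ for $w$ of weight $\nu$, both in $D$ and in $\widetilde D$. In particular, $\zeta_a=\ell_a^p-\hbar^{p-1}\ell_a$ is central in $D$.

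Let $f\in R$ have weight $\nu$. Then $w=s(f^p)$ has a lift $\tilde w$ of weight $p\nu$, and
\[
[\zeta_a,\tilde w]=\tilde w\big((\ell_a+p\nu_a\hbar)^p-\ell_a^p-p\nu_a\hbar^p\big)\equiv-p\nu_a\hbar^p\tilde w\pmod{p^2}.
\]
Thus $\{\zeta_a,w\}_Z=\nu_aw$. Since $s$ is Poisson, also $\{s(\lambda_a^p),w\}_Z=\nu_aw$. So $s(\lambda_a^p)-\zeta_a$ is a Poisson central element of $Z\simeq P[t]$ of degree $pd$. The Poisson center of $P$ is $P^p$, whose degrees are multiples of $p^2>pd$. Hence
\[
s(\lambda_a^p)\in\zeta_a+k\hbar^p .
\]

It follows that $s(\lambda_a^p)$ maps to a scalar $\mu_a^p$ in $A_c$. Therefore $s$ induces a filtered homomorphism
\[
k[X_\mu]^{(1)}=P^T/(\lambda_1^p-\mu_1^p,\dots,\lambda_r^p-\mu_r^p)\longrightarrow Z(A_c).
\]
Its associated graded is the inclusion of $k[X]^p$ in $\gr Z(A_c)$. The latter lies in the Poisson center of $k[X]$, which is $k[X]^p$ by (R2). Both claims follow. \qed

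\subsection{Proof of Theorem~\ref{thm:main}, part (b)}
By (a), $A_c$ is finite over its center, so $V$ is finite-dimensional. The point $x$ defines the character $f^p\mapsto f(x)^p$ of $P^T$. Set
\[
E=D^T\otimes_{P^T}k .
\]
This is a finite $k[t]$-algebra, and $V$ is a module over $E_1=E/uE$. Take $T$-invariants in Theorem~\ref{thm:rigid}(b), specialize at $x$, and pass to the limit in $N$. We get
\[
E\otimes_{k[t]}k[[u]]\simeq E_1\otimes_kk[[u]] .
\]
Choose a field extension $K'$ of $k(t)$ containing both $k((u))$ and $k((t))$. Then $V\otimes_kK'$ is a module over $E\otimes_{k[t]}K'$.

On the other hand, $E\otimes_{k[t]}K'=D^T\otimes_{Z^T}K'$ for the homomorphism $\chi\colon Z^T=P^T[t]\to k[[t]]$ given by $x$ on $P^T$ and by $\chi(t)=t$. Since $s$ is the inclusion modulo $t$, the point of $\cX_k$ attached to $\chi$ is $x$. The bracket of $\cX_k$ has rank $2m$ at $x$, because the $\lambda_a$ are Poisson central in $k[\cX]$. By Proposition~\ref{prop:generic}, $p^m$ divides $\dim_{K'}(V\otimes_kK')=\dim V$. \qed

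\section{Existence of rigid covers}\label{s:cover}

In this section the ground field is $\C$, and we use only Sections~\ref{ss:css}--\ref{ss:covers}.

\subsection{Statement}

\begin{theorem}\label{thm:cover}
After multiplying its grading by a positive integer, every conical symplectic singularity $X$ has a rigid cover.
\end{theorem}

The proof is given in Sections~\ref{ss:class}--\ref{ss:proof-cover}. Choose $\C^\times$-equivariant line bundles $L_1,\dots,L_r$ on $\cY$ whose Chern classes on $Y^\circ$ form a basis of $\fP$. For $\nu\in\Z^r$, set $L^\nu=\bigotimes_aL_a^{\nu_a}$. Let $\widehat\cY\to\cY$ be the $T$-torsor with sheaf of functions $\bigoplus_\nu L^\nu$. We shall prove that
\[
M=\Spec\bigoplus_{\nu\in\Z^r}H^0(\cY,L^\nu)
\]
is a rigid cover. By construction, $\C[M]^T=\C[\cX]$.

\subsection{The class group of $\cY$}\label{ss:class}

\begin{lemma}\label{lem:class}
The quotient of $\Pic(\cY^\circ)$ by the classes $L^\nu$ is torsion.
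\end{lemma}

\begin{proof}
By Theorem~\ref{thm:Nam}(a) and the $\Q$-factoriality of $Y$, this is true for $\Pic(Y^\circ)$. It thus suffices to show that a line bundle $F$ on $\cY^\circ$ which is trivial on $Y^\circ$ is trivial. We give $F$ a $\C^\times$-equivariant structure.

Let $\cY_j^\circ$ be the preimage in $\cY^\circ$ of the $j$th term of a complete flag in $\fP$, so that $\cY^\circ_0=Y^\circ$. Its complement in the corresponding subvariety of $\cY$ has codimension $\ge4$. By the finiteness theorem \cite[Exp.~VIII]{SGA2} and the properness of $\cY\to\cX$, the graded $\C[\cX]$-module $H^1(\cY_j^\circ,F)$ is finitely generated. It vanishes for $j=0$. The long exact sequence for the divisor $\cY^\circ_{j-1}\subset\cY_j^\circ$ and the graded Nakayama lemma then show that it vanishes for all $j$.

Consequently, a homogeneous trivializing section on $Y^\circ$ extends to a homogeneous section on $\cY^\circ$. The closure in $\cY$ of its zero divisor is $\C^\times$-stable. If nonempty, it meets $Y$, and does so in codimension at most one in $Y$. It would then meet $Y^\circ$, which is impossible.
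\end{proof}

\subsection{The Poisson structure on the torsor}

\begin{prop}\label{prop:torsor}
The bracket of $\cY$ extends to a $T$-invariant Poisson bracket of degree $-d$ on $\widehat\cY$, nondegenerate over $\cY^\circ$. There is a basis $\lambda_1,\dots,\lambda_r$ of $\fP^*$ such that $\{\lambda_a,f\}=\nu_af$ for $f$ of weight $\nu$.
\end{prop}

\begin{proof}
Cover $\cY$ by $\C^\times$-stable affine open sets $\cY_i$ on which each $L_a$ has a homogeneous generator $e_{a,i}$. Fix $a$ and set $g_{ij}=e_{a,i}/e_{a,j}$. The Poisson derivations $\theta_{ij}=g_{ij}^{-1}\{g_{ij},\cdot\}$ form a \v Cech cocycle of degree $-d$. Gluing the trivial first order deformations of the $\cY_i$ by $1+\epsilon\theta_{ij}$ gives a graded Poisson deformation of $Y$ over $\C[\fP][\epsilon]/(\epsilon^2)$, with $\deg\epsilon=d$.

By Theorem~\ref{thm:Nam}(b), this is the pull-back of $\cY$ along $\mu\mapsto\mu+\epsilon v_a$ for some $v_a\in\fP$. Over $\mu=0$, its Kodaira--Spencer class is represented by $\dd\log g_{ij}$. So $v_a$ is a nonzero multiple of $c_1(L_a)$, and the $v_a$ form a basis of $\fP$. After composing with an automorphism of $\cY$, we may assume that the isomorphism with the pull-back is the identity modulo $\epsilon$. Its $\epsilon$-component then gives Poisson derivations $\theta_{a,i}$ of $\cO(\cY_i)$, of degree $-d$, such that
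\[
\theta_{a,i}-\theta_{a,j}=\theta_{ij},\qquad\theta_{a,i}(\lambda_b)=-\delta_{ab}
\]
for a suitable basis $\lambda_b$ of $\fP^*$.

Over $\cY_i$, extend the bracket of $\cY$ to an alternating biderivation of $\widehat\cY$ by
\[
\{e_{a,i},f\}=\theta_{a,i}(f)\,e_{a,i},\qquad\{e_{a,i},e_{b,i}\}=0\qquad(f\in\cO(\cY_i)).
\]
On overlaps, these extensions agree whenever one argument comes from $\cY$. Their differences therefore form a cocycle with values in $\cO_\cY\otimes\bigwedge^2\operatorname{Lie}T$. Since $H^1(\cY,\cO)=0$, we can modify the brackets $\{e_{a,i},e_{b,i}\}$ to obtain a global $T$-invariant biderivation of degree $-d$. It satisfies $\{\lambda_a,f\}=\nu_af$.

Let $\mathsf J$ be its Jacobiator, an alternating triderivation of degree $-2d$. Since the $\theta_{a,i}$ are Poisson derivations, $\mathsf J$ vanishes when two arguments come from $\cY$. Hence
\[
f\longmapsto(e_{a,i}e_{b,i})^{-1}\,\mathsf J(e_{a,i},e_{b,i},f)
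\]
is a globally defined derivation of $\cO_\cY$ of degree $-2d$. It kills $\fP^*$ for degree reasons. If it were nonzero, a coefficient of its term of lowest order in $\lambda_1,\dots,\lambda_r$ would be a nonzero derivation of $\C[X]$ of degree $\le-2d$. This contradicts Lemma~\ref{lem:positive}. The remaining components of $\mathsf J$ are then global functions on $\cY$ of degree $-2d$, so $\mathsf J=0$.

Finally, over $\cY^\circ$, the Hamiltonian fields of the $\lambda_a$ span the directions of $T$. Those of functions on $\cY$ project onto the tangent spaces to the fibres of $\cY^\circ\to\fP$, and those of the $e_{a,i}$ project onto a basis of $\fP$. So the bracket is nondegenerate there.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cover}}\label{ss:proof-cover}
Let $\Omega\subset\cY^\circ$ be the open set on which $\cY\to\cX$ is an isomorphism. By Theorem~\ref{thm:Nam}(c), its complement has codimension $\ge2$ in both $\cY$ and $\cX$. Thus $\Cl(\cX)=\Pic(\Omega)=\Pic(\cY^\circ)$, and $\C[M]$ is the Veronese subring of the Cox ring of $\cX$ attached to the subgroup $\Z^r$.

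\smallskip
\emph{$M$ has symplectic singularities.}
The variety $\cX$ is klt and has a contracting $\C^\times$-action. The Cox ring of such a variety is finitely generated and has canonical, hence rational, singularities, see \cite{Bra22}, which builds on \cite{GOST15}. By Boutot's theorem \cite{Bou87}, $M$ is a normal variety with rational singularities.

The preimage $\widehat\Omega$ of $\Omega$ in $M$ is the restriction of the torsor $\widehat\cY$. Its ring of functions is $\C[M]$, so its complement has codimension $\ge2$. By Proposition~\ref{prop:torsor}, $\widehat\Omega$ is symplectic, and hence so is $M^{\rm reg}$. In particular, the canonical class of $M$ is trivial. Thus $M$ is Gorenstein and has symplectic singularities.

\smallskip
\emph{$M$ is conical.}
Let $w_1,\dots,w_l\in\Z\times\Z^r$ be the degrees and weights of a set of nonconstant homogeneous generators of $\C[M]$, and set $w_0=(1,0)$. Suppose that $\sum_{i\ge0}n_iw_i=0$ with integers $n_i\ge0$. The corresponding monomial in the generators is a nonzero element of $\C[\cX]$ of degree $-n_0$. Hence $n_0=0$ and the monomial is a constant.

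A homogeneous unit of weight $\nu$ trivializes $L^\nu$, so it has weight zero and is constant. Therefore all $n_i$ vanish. It follows that some integral linear form is positive on $w_0,\dots,w_l$. This form defines a conical grading on $\C[M]$. It multiplies the grading of $\C[\cX]$ and the degree of the bracket by the same positive integer.

\smallskip
\emph{$M$ is rigid.}
By Lemma~\ref{lem:class}, $\Cl(M)=\Pic(\widehat\Omega)=\Pic(\Omega)/\Z^r$ is torsion. The singular locus of $M$ is a finite union of symplectic leaves, so it remains to exclude a leaf $\Sigma$ of codimension $2$.

Over the open subset of $\fP$ where $\cY=\cX$, we have $M=\widehat\cY$, whose singular locus has codimension $\ge4$. So the moment map $\Sigma\to\fP$ is nowhere submersive. As $\Sigma$ is symplectic, every point of $\Sigma$ has a stabilizer of positive dimension in $T$. Only finitely many stabilizers occur. Hence a one-dimensional subtorus $T_0$ fixes $\Sigma$ pointwise.

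The quotient map $M\to M/\!\!/T_0$ is injective on $\Sigma$, and all its fibres have positive dimension. The union of the fibres which meet $\Sigma$ therefore has codimension at most one, and it meets $\widehat\Omega$. The $T_0$-orbits in $\widehat\Omega$ are free and closed in $M$. But each fibre of the quotient contains only one closed orbit, which in our case is a fixed point. This contradiction completes the proof. \qed

\section{Applications}\label{s:app}

In this section we record some consequences of Theorem~\ref{thm:1}.

\subsection{The extreme leaves}

\begin{corollary}
Let $p\gg0$ and let $A$ be a filtered quantization of $X_k$.
\begin{enumerate}
\item Over the smooth locus of its center, $A$ is an Azumaya algebra of degree $p^{\dim X/2}$.
\item Only finitely many simple $A$-modules have dimension prime to $p$, and their central characters are zero-dimensional leaves.
\end{enumerate}
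\end{corollary}

\begin{proof}
By Theorem~\ref{thm:1}(a) and (R2), $A$ is a maximal Cohen--Macaulay $Z(A)$-module of rank $p^{\dim X}$. Its fibre at a smooth point thus has dimension $p^{\dim X}$. It also has a simple module of dimension at least $p^{\dim X/2}$, which proves (a). For (b), there are finitely many zero-dimensional leaves, and each fibre of $A$ is finite-dimensional.
\end{proof}

\subsection{Symplectic reflection algebras and Coulomb branches}
For a finite group $\Gamma\subset Sp_{2n}(\C)$, the quotient $\C^{2n}/\Gamma$ is a conical symplectic singularity \cite{Bea00}. It is quantized by the spherical subalgebras $eH_{1,c}e$ of the symplectic reflection algebras of \cite{EG02}. The Coulomb branch of a reductive group $G$ and a representation $\mathbf N$ \cite{BFN18} has symplectic singularities by \cite{Bel23}. In both cases, the quantizations form a flat filtered family over an affine space of parameters. This family has a model over a finitely generated ring, so the parameters can be specialized to arbitrary elements of $k$.

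\begin{corollary}
For $p\gg0$ and all parameters in $k$, the conclusions of Theorem~\ref{thm:1} hold for
\begin{enumerate}
\item the spherical symplectic reflection algebras $eH_{1,c}e$ of any finite group $\Gamma\subset Sp_{2n}(\C)$;
\item the quantized Coulomb branch of any pair $(G,\mathbf N)$ whose Coulomb branch is conical for its standard grading.
\end{enumerate}
\end{corollary}

\subsection{An example without a resolution}
Let $X=\C^{2n}/\{\pm1\}$ with $n\ge2$. This singularity is rigid and has no symplectic resolution. Its quantization $A$ is the even part of the $n$th Weyl algebra, and $\Spec Z(A)=X_k^{(1)}$ has two leaves. On the open leaf, every simple module has dimension $p^n$. At the origin, the module $k[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p)$ splits into its even and odd parts, of dimensions $(p^n\pm1)/2$. These are prime to $p$, so the exponent in Theorem~\ref{thm:1}(b) is attained on both leaves.

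\end{document}
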